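\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks, citecolor=blue, linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{assumption}{Assumption}
\newtheorem{example}{Example}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Gap}{Gap}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Dom}{Dom}

\begin{document}

\title{Convergence rates beyond the diffusive lower bound for componentwise accept-reject-based Markov chains}
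\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Componentwise Metropolis-Hastings and Gibbs samplers explore their target diffusively. On a smooth log-concave target with dimension $d$ and condition number $\kappa$, a random scan can need order $\kappa d$ updates per effective sample, however its updates are designed or tuned. It is shown that this order can be beaten without gradients and with no loss in the dimension. A componentwise chain is constructed which reuses its proposal directions and acceptance variables and leaves the target exactly invariant. Its spectral gap is determined up to universal constants, as a function of the tuning parameters, for every smooth log-concave target. With the best tuning it needs order $\kappa^{2/3} d$ updates per effective sample, and it can be simulated exactly from density evaluations at a further logarithmic cost. Bounds in total variation and Wasserstein distances follow. The theory is applied to Bayesian logistic regression and to non-Gaussian Markov random fields, where the number of sweeps on a grid of side $n$ drops from order $n^2$ to order $n^{4/3}$.
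\end{abstract}

\section{Introduction}
\label{sec:intro}

Metropolis-Hastings algorithms \cite{hastings, metropolis} and other accept-reject-based (ARB) Markov chains are widely used because they preserve the target exactly and need only evaluations of its unnormalized density. Brown and Jones \cite{brownjones} bounded the convergence rates of such chains from below in terms of the acceptance probability, allowing both non-reversible and componentwise updates. Those bounds identify tunings which must fail. They leave open how fast a well-designed chain can be, and whether non-reversibility can change the order of its complexity in high dimensions.

The standard setting for this question is a log-concave target on $\R^d$ with condition number $\kappa$. Suitably tuned random walk Metropolis-Hastings has relaxation time $O(\kappa d)$ \cite{alpw}. So do the random scan Gibbs sampler \cite{alz} and random scan Metropolis-within-Gibbs \cite{secchi}, and for these two the order is attained on Gaussian targets \cite{amit}. In optimization, momentum reduces the corresponding cost to $\kappa^{1/2} d$ coordinate updates \cite{nesterov}. It has long been hoped that persistent motion could give a similar gain in sampling \cite{adler, dhn, gustafson}.

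Such a gain is known for Gaussian targets \cite{foxparker}. For general log-concave targets it is known for continuous-time dynamics, including underdamped Langevin diffusion and randomized Hamiltonian Monte Carlo with exact flows \cite{clw, eberle, luwang}. The corresponding bound for the zigzag process, which is componentwise, remains diffusive \cite{luwang}. Implementable accelerated methods have paid a power of the dimension. A discretized Langevin algorithm attains the factor $\kappa^{5/6}$ with polynomial dependence on $d$ and on the accuracy \cite{acz}. A proximal bouncy particle sampler uses order $\kappa^{1/2} d^{1/4}$ full gradients from a warm start, up to logarithms \cite{cclz}, which amounts to $\kappa^{1/2} d^{5/4}$ partial derivatives. A recent analysis of persistent Metropolis chains for convex potentials takes full-dimensional steps with variance of order at most $1/d$ \cite{flow}. No bound which is both linear in $d$ and sublinear in $\kappa$ appears to be available.

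The main result here is such a bound. A componentwise chain, called the clocked Metropolis chain, is shown to produce an effectively independent sample with $O(\kappa^{2/3} d)$ coordinate updates. The constant is universal, and only log-concavity and a bound on the Hessian are assumed. More precisely, Theorem~\ref{thm:main} gives matching upper and lower bounds on the spectral gap for each such target, and so identifies the best tuning up to constants.

The single-coordinate move is not new. Retaining the acceptance variable as an energy reserve goes back to Creutz \cite{creutz}, and retaining the direction is the idea of the guided walk \cite{gustafson}. Their combination is Hamiltonian dynamics with Laplace momentum \cite{ndl, nzs}, which in one dimension is reflective slice sampling \cite{neal}. Random durations are taken from \cite{bourabee}, and asynchronous time stepping is familiar in mechanics \cite{lew}. The new ingredients are a random schedule which keeps the clocks of the coordinates close together, and a dimension-free estimate of the error caused by moving them one at a time.

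Section~\ref{sec:chains} defines the chains. Section~\ref{sec:lower} gives the diffusive lower bound for random scans, and Section~\ref{sec:rate} contains the main results. Applications are in Section~\ref{sec:app}, and Section~\ref{sec:final} discusses what remains open. The longer proofs are in the Appendix.

\section{Componentwise Markov chains}
\label{sec:chains}

Let $\Pi$ be a probability measure on $\R^d$ with density $\pi \propto e^{-U}$. Write $|\cdot|$ for the Euclidean norm and $\theta^{(-k)}$ for $\theta$ with its $k$th coordinate removed. The letters $c$ and $C$ denote positive universal constants which may change from line to line.

\begin{assumption}
\label{ass}
The function $U$ is convex and twice continuously differentiable, and $|\nabla \partial_k U(\theta)| \le L$ for all $k$ and $\theta$.
\end{assumption}

The last condition holds whenever $\nabla U$ is $L$-Lipschitz. Let $C_P$ be the smallest constant such that $\Var_\Pi f \le C_P \int |\nabla f|^2 d\Pi$ for all smooth, compactly supported $f$. It is finite for every log-concave target \cite{bobkov}. Throughout, $\kappa \ge 1$ is an upper bound on $L C_P$. If $U$ is $m$-strongly convex, then $C_P \le 1/m$, so the usual condition number $\kappa = L/m$ may be used.

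For a Markov kernel $P$ with invariant distribution $\Pi$, set
\[
\Gap(P) = 1 - \sup\Big\{ \norm{Pf}_{L^2(\Pi)} : \int f d\Pi = 0, \ \norm{f}_{L^2(\Pi)} = 1 \Big\}.
\]
The cost per effective sample is the mean number of coordinate updates in one iteration divided by $\Gap(P)$. A sweep means $d$ updates.

\subsection{Reusing the direction and the acceptance variable}

A Metropolis update of coordinate $k$ with step length $t$ can be generated from one variable $p_k$ with the Laplace density $e^{-|p|}/2$. It proposes $\theta'$ with $\theta_k' = \theta_k + t \sgn p_k$, and accepts if $U(\theta') - U(\theta) \le |p_k|$. Equivalently, it accepts if $\theta_k'$ lies in the compact interval
\[
I_k(\theta, p) = \big\{ y : U(y, \theta^{(-k)}) \le U(\theta) + |p_k| \big\}.
\]

Now retain $p_k$, and define a map $\Phi_k^t$ on pairs $(\theta, p) \in \R^d \times \R^d$ as follows. Move $\theta_k$ at unit speed for time $t$, starting in the direction $\sgn p_k$ and reflecting at the endpoints of $I_k(\theta, p)$. Call the new point $\theta'$. Give $p_k'$ the sign of the final direction and the modulus
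\[
|p_k'| = |p_k| + U(\theta) - U(\theta').
\]
All other coordinates are unchanged. Thus an acceptable proposal is accepted after one evaluation of $U$, and an unacceptable one is folded back into the interval.

The maps $(\Phi_k^t)_{t \in \R}$ form the flow of $\dot\theta_k = \sgn p_k$, $\dot p_k = -\partial_k U(\theta)$. They preserve the product of $\Pi$ and $d$ Laplace distributions. Indeed, given the other coordinates and $U(\theta) + |p_k|$, the pair $(\theta_k, \sgn p_k)$ is uniform on $I_k \times \{-1, 1\}$, and $\Phi_k^t$ rotates this set viewed as a circle.

\subsection{The clocked Metropolis chain}

There are two tuning parameters, a step scale $h$ and a mean duration $T$. Each coordinate carries a lag $a_k$, which records how far it has fallen behind a common clock. Put
\[
q(a) = \frac{e^{-|a|/h}}{2h}, \qquad \beta(p) = \frac{L^2 h^3}{p^2 + L h^2}.
\]
One iteration from $\theta$ has three steps.
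\begin{enumerate}
\item Draw, independently, Laplace variables $p_1, \ldots, p_d$, lags $a_1, \ldots, a_d$ with density $q$, and an exponential time $\tau$ with mean $T$.
\item Until time $\tau$, let all lags increase at unit speed, and for each $k$ do the following.
\begin{enumerate}
\item At rate $1/h$, select coordinate $k$. If $a_k > 0$, draw $b < 0$ with density $2q(b)$, apply $\Phi_k^{a_k - b}$, and set $a_k = b$.
\item At rate $\beta(p_k)$, replace $(p_k, a_k)$ by $(-p_k, -a_k)$.
\end{enumerate}
\item Return the current $\theta$ and discard $(p, a)$.
\end{enumerate}
Denote the resulting kernel on $\R^d$ by $P_{h,T}$. Step 2(a) is a random scan in which a coordinate that is behind takes a step long enough to get slightly ahead. It makes at most $dT/h$ updates per iteration on average. Step 2(b) is rare for small $h$ and does not evaluate $U$.

\section{A lower bound for random scans}
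\label{sec:lower}

Consider first a random scan $P_{RS} = \sum_k \lambda_k K_k$ with no retained variables. Here the $\lambda_k$ are selection probabilities, and $K_k$ is any $\Pi$-invariant kernel which changes only coordinate $k$. For comparison with $P_{h,T}$, let $P_{RS}^{(N)}$ be $P_{RS}$ run for a random number of steps, geometric on $\{0, 1, \ldots\}$ with mean $N$. The following bound is classical for reversible updates (see, e.g., \cite{amit}), but reversibility is not needed.

\begin{proposition}
\label{prop:lower}
For every nonconstant $f \in L^2(\Pi)$,
\[
\Gap\big(P_{RS}^{(N)}\big) \le 2N \, \frac{\sum_k \lambda_k \E_\Pi \Var(f \mid \theta^{(-k)})}{\Var_\Pi f}.
\]
\end{proposition}

\begin{example}
\label{ex:gauss}
Let $d \ge 2$, $u = d^{-1/2}(1, \ldots, 1)$ and $0 < m \le L$, and let $\Pi$ be Gaussian with precision matrix $L I_d - (L - m) u u^T$. The function $f(\theta) = u \cdot \theta$ has variance $1/m$ and conditional variances at most $2/(dL)$. With $\kappa = L/m$,
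\[
\Gap\big(P_{RS}^{(N)}\big) \le \frac{4N}{\kappa d}.
\]
Hence no choice of proposals, acceptance functions or selection probabilities brings the cost below $\kappa d / 4$.
\end{example}

\section{The convergence rate of the clocked chain}
\label{sec:rate}

\subsection{Matching upper and lower bounds}

\begin{theorem}
\label{thm:main}
Let Assumption~\ref{ass} hold and let $0 < h \le \min\{L^{-1/2}, T\}$. Then $P_{h,T}$ is reversible with respect to $\Pi$ and positive semidefinite, and
\[
c \left( 1 + \frac{C_P}{T^2} + \frac{L^2 h^3 C_P}{T} \right)^{-1}
\le \Gap(P_{h,T}) \le
C \left( 1 + \frac{C_P}{T^2} + \frac{L^2 h^3 C_P}{T} \right)^{-1}.
\]
\end{theorem}

The constants depend on neither the dimension nor the target. Multiplying $1/\Gap(P_{h,T})$ by $T/h$ shows that the number of sweeps per effective sample has the order of
\begin{equation}
\label{eq:cost}
\frac{T}{h} + \frac{C_P}{Th} + L^2 h^2 C_P.
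\end{equation}
The product of these three terms is $(L C_P)^2$. Their sum is therefore smallest when each equals $(L C_P)^{2/3}$, which leads to the tuning
\begin{equation}
\label{eq:tuning}
h = \kappa^{-1/6} L^{-1/2}, \qquad T = \kappa^{1/2} L^{-1/2}.
\end{equation}
The step scale $h = L^{-1/2}$, which is natural for ordinary Metropolis updates, is too large here. By \eqref{eq:cost}, it costs at least order $L C_P$ sweeps for every $T$.

\subsection{Total variation and Wasserstein distances}

Let $\mathcal{W}_1$ be the Wasserstein distance of order one for the Euclidean metric.

\begin{corollary}
\label{cor:main}
There is a universal $\rho < 1$ such that, under Assumption~\ref{ass} and \eqref{eq:tuning}, the following hold. An iteration uses at most $\kappa^{2/3} d$ coordinate updates on average. If $\chi = \norm{d\nu/d\Pi - 1}_{L^2(\Pi)} < \infty$, then for every positive integer $t$,
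\[
\norm{\nu P_{h,T}^t - \Pi}_{\mathrm{TV}} \le \tfrac12 \chi \rho^t,
\qquad
\mathcal{W}_1(\nu P_{h,T}^t, \Pi) \le C_P^{1/2} \chi \rho^t.
\]
For every $f \in L^2(\Pi)$, the asymptotic variance of the sample mean is at most $2 \Var_\Pi f / (1 - \rho)$.
\end{corollary}

\begin{proof}
Here $T/h = \kappa^{2/3}$, and each term in the parentheses of Theorem~\ref{thm:main} is at most one. Thus $\Gap(P_{h,T}) \ge 1 - \rho$ for a universal $\rho < 1$, and
\[
\Big| \int f \, d(\nu P_{h,T}^t) - \int f \, d\Pi \Big| \le \chi \rho^t (\Var_\Pi f)^{1/2}.
\]
Apply this to indicators and to $1$-Lipschitz functions. The last claim follows from the spectral theorem.
\end{proof}

\subsection{The number of density evaluations}

A reflection involves an endpoint of $I_k$, which is the root of a one-dimensional equation. Neither an exact root finder nor an approximation of the chain is needed. As usual, arithmetic on real numbers is taken to be exact.

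\begin{proposition}
\label{prop:exact}
Let Assumption~\ref{ass} and \eqref{eq:tuning} hold, and suppose the initial distribution satisfies $\nu \le M \Pi$. Then each iteration of $P_{h,T}$ can be simulated exactly with an expected number of evaluations of $U$ at most $C \kappa^{2/3} d \log(2 M \kappa)$.
\end{proposition}

In particular, total variation error $\varepsilon \in (0, 1/2)$ is reached with an expected
\[
O\big( \kappa^{2/3} d \, \log(2M\kappa) \log(M/\varepsilon) \big)
\]
evaluations of the unnormalized density and no evaluations of its derivatives.

\subsection{Comparison with hypocoercive methods}

If all coordinates moved at once, step 2 would be a Hamiltonian flow. Such flows can be analyzed by testing against functions $p \cdot \nabla \varphi(\theta)$ and using Bochner's identity \cite{clw, dms, eberle, luwang}. That idea is used here too, and it accounts for the first two terms in Theorem~\ref{thm:main}.

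The third term is the price of moving one coordinate at a time. Informally, the lags perturb $p_k$ by $\int \partial_k U \, da_k$. If the step lengths were independent of the schedule, the lags would be random walks, and this perturbation would act as a friction of order $Lh$. In the clocked chain the lags stay of order $h$. Integration by parts then leaves a boundary term and $\int a_k \, d(\partial_k U)$, which acts as a friction of order only $L^2 h^3$. The proof makes this precise by averaging each term of the test function over its own lag. All estimates are at a single time under a product measure, so trajectories are never compared and no factor of $d$ arises. Step 2(b) controls an error term caused by reflections.

\section{Applications}
\label{sec:app}

\subsection{Bayesian logistic regression}

Let $X$ be an $n \times d$ design matrix of full column rank with rows $X_i^T$, and let $Y_i \in \{0, 1\}$. With Zellner's $g$-prior, as in \cite{brownjones}, the posterior has
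\[
U(\theta) = \sum_{i=1}^n \big[ \log(1 + e^{X_i^T \theta}) - Y_i X_i^T \theta \big] + \frac{1}{2g} \theta^T X^T X \theta.
\]
The Hessian lies between $g^{-1} X^T X$ and $(1/4 + 1/g) X^T X$. So one may take
\[
L = \Big( \frac14 + \frac1g \Big) \lambda_{\max}(X^T X),
\qquad
\kappa = \Big( 1 + \frac{g}{4} \Big) \frac{\lambda_{\max}(X^T X)}{\lambda_{\min}(X^T X)}.
\]
Suppose the entries of $X$ are independent and identically distributed with mean zero, variance one and a finite fourth moment, and that $d/n \to \gamma \in (0, 1)$. The extreme eigenvalues of $X^T X / n$ then converge almost surely to $(1 \pm \sqrt\gamma)^2$ \cite{baiyin}. For $g \ge 1$, the tuning \eqref{eq:tuning} has $h$ of order $n^{-1/2} g^{-1/6}$ and $T$ of order $(g/n)^{1/2}$. It needs $O(g^{2/3})$ sweeps per effective sample, whereas the guarantees in \cite{alz, secchi} give $O(g)$. For the unit information choice $g = n$, these are $O(n^{2/3})$ and $O(n)$. With $X\theta$ stored, an evaluation of $U$ along a coordinate line takes $O(n)$ operations.

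With a flat prior, Assumption~\ref{ass} holds with $L = \lambda_{\max}(X^T X)/4$ whenever the posterior is proper. Theorem~\ref{thm:main} then applies although $U$ is not strongly convex.

\subsection{Markov random fields}

Fix $r \ge 1$ and index the coordinates by $\{1, \ldots, n\}^r$, so that $d = n^r$. Set $\theta_i = 0$ outside this box and let
\[
U(\theta) = \sum_{i \sim j} V(\theta_i - \theta_j),
\]
where the sum is over lattice edges meeting the box and $V$ is an even $C^2$ function with $0 < c_1 \le V'' \le c_2$. The orders below may depend on $r$, $c_1$ and $c_2$. The Hessian lies between $c_1$ and $c_2$ times the Dirichlet Laplacian, whose eigenvalues lie in $[\lambda_1, 4r]$ with $\lambda_1$ of order $n^{-2}$. By Corollary~\ref{cor:main}, $O(n^{4/3})$ sweeps per effective sample suffice.

Every random scan of Section~\ref{sec:lower} needs order $n^2$ sweeps. To see this, let $u$ be the unit eigenvector for $\lambda_1$, which has $u_k^2 \le 2^r/d$, and let $f(\theta) = u \cdot \theta$. Integration by parts gives $\mathrm{Cov}_\Pi(f, u \cdot \nabla U) = 1$ and $\E_\Pi (u \cdot \nabla U)^2 \le c_2 \lambda_1$, so $\Var_\Pi f \ge 1/(c_2 \lambda_1)$. The conditional variances of $f$ are at most $u_k^2/(2 r c_1)$, and Proposition~\ref{prop:lower} gives the claim.

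\section{Final remarks}
\label{sec:final}

The order $\kappa d$ is not forced by componentwise moves, by exact invariance, or by the absence of gradients. Retaining two scalars per coordinate reduces it to $\kappa^{2/3} d$ for all smooth log-concave targets.

Two questions are not settled here. First, Theorem~\ref{thm:main} shows that the exponent $2/3$ is sharp for the clocked chain in the stated range of tunings, but the general limit for lifted chains is a square root \cite{clp, eberle}. It is open whether another componentwise chain attains $\kappa^{1/2} d$ under Assumption~\ref{ass}. Second, the results concern convergence rates, asymptotic variances and warm starts. If $\chi$ is exponentially large in $d$, then Corollary~\ref{cor:main} requires order $d$ iterations of burn-in, and no acceleration of that phase is claimed.

\appendix

\section{Proofs for Section~\ref{sec:lower}}

Both appendices use the following identities. Let $G$ generate a contraction semigroup on a real Hilbert space, with $\Dom(G^*) = \Dom(G)$, and put $\cE(F) = -\ip{F}{GF}$. Given $f$ and $T > 0$, let
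\[
F = (I - T G^*)^{-1} f, \qquad \cD = \ip{f}{f - F} = \ip{f}{f - (I - TG)^{-1} f}.
\]
Since $F - f = T G^* F$,
\begin{equation}
\label{eq:resolvent}
\cD = \norm{f - F}^2 + T \cE(F),
\qquad
T \ip{F}{Gu} = \ip{F - f}{u} \quad \text{for } u \in \Dom(G).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Assume $f$ has mean zero. Take $G = P_{RS} - I$ and $T = N$, so that $P_{RS}^{(N)} = (I - NG)^{-1}$. Let $f_k = f - \E(f \mid \theta^{(-k)})$ and $V = \sum_k \lambda_k \norm{f_k}^2$. Then $(I - K_k) f = (I - K_k) f_k$. Since $K_k$ is a contraction, $\norm{(I - K_k^*) F}^2 \le 2 \ip{F}{(I - K_k) F}$. By \eqref{eq:resolvent},
\[
\cD = N \sum_k \lambda_k \ip{(I - K_k^*) F}{f_k} \le N \sqrt{2 \cE(F) V} \le \sqrt{2 N V \cD}.
\]
Thus $\Gap(P_{RS}^{(N)}) \norm{f}^2 \le \cD \le 2NV$.
\end{proof}

\section{Proofs for Section~\ref{sec:rate}}

Multiplying positions, lags and time by $L^{1/2}$ reduces everything to $L = 1$ and $h \le 1$, which is assumed from now on. Then
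\begin{equation}
\label{eq:beta}
\beta(p) = \frac{h^3}{p^2 + h^2}, \qquad \beta(p) \le h, \qquad p^2 \beta(p) \le h^3.
\end{equation}

Let $\mu$ be the law of $(\theta, p, a)$ when $\theta \sim \Pi$ and $(p, a)$ is drawn as in step 1. Expectations, inner products and $\norm{\cdot}$ refer to $\mu$. For vectors and matrices, $\norm{\cdot}^2$ is summed over the entries. Write
\[
z = (\theta, p), \quad v_k = \sgn p_k, \quad \sigma_k = \sgn a_k, \quad \beta_k = \beta(p_k), \quad g_k = \partial_k U,
\]
where $\partial_k$ always means $\partial/\partial\theta_k$. The null set on which some $p_k$ vanishes is ignored.

\subsection{The generator}

Let $R_k$ be composition with $(p_k, a_k) \mapsto (-p_k, -a_k)$, and let $R = R_1 \cdots R_d$. Call $F$ \emph{$k$-odd} if $R_k F = -F$. If $a^{k \to b}$ denotes $a$ with $a_k$ replaced by $b$, define
\[
E_k F(z, a) = \int F\big( \Phi_k^{a_k - b} z, \, a^{k \to b} \big) q(b) \, db.
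\]
The change of variables $(z, a) \mapsto (\Phi_k^{a_k} z, a)$ preserves $\mu$ and turns $E_k$ into integration over $a_k$. Hence $E_k$ is an orthogonal projection. It commutes with multiplication by $v_j$ for $j \ne k$. It also commutes with every $R_j$, because negating $p_k$ reverses $\Phi_k$ and $q$ is even.

Let $H_k = v_k \partial_k - g_k \partial_{p_k}$ be the derivative along $\Phi_k$. If $u$ does not depend on $a_k$ and is absolutely continuous along this flow, then invariance of $\mu$ under the flow gives
\begin{equation}
\label{eq:flow}
\norm{u \circ \Phi_k^t - u} \le |t| \, \norm{H_k u},
\qquad
\norm{u - E_k u} \le 2h \norm{H_k u}.
\end{equation}

Let $1_k^{\pm}$ denote multiplication by the indicator of $\{\pm a_k > 0\}$. The process in step 2 has generator
\[
G = G_0 + \sum_k J_k + \sum_k \beta_k (R_k - I),
\qquad
G_0 = \sum_k \partial_{a_k},
\qquad
J_k = \frac{2}{h} 1_k^+ E_k 1_k^- - \frac{1}{h} 1_k^+.
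\]
Since $\log q$ is Lipschitz, simultaneous translation of the lags is a strongly continuous group on $L^2(\mu)$. Its generator is $G_0$, and $G_0^* = -G_0 + h^{-1} \sum_k \sigma_k$ on the same domain. The other terms of $G$ are bounded. Thus $\Dom(G) = \Dom(G^*) = \Dom(G_0)$, and expanding in the number of jumps identifies $e^{tG}$ with the transition semigroup.

Let $\norm{W}_*$ be the smallest constant such that $|\ip{F}{W}| \le \norm{W}_* \, \cE(F)^{1/2}$ for all $F \in \Dom(G)$.

\begin{lemma}
\label{lem:generator}
The measure $\mu$ is invariant and $G^* = RGR$. Moreover:
\begin{enumerate}
\item[(i)] If $E_k W_k = 0$ for every $k$, then $\norm{\sum_k W_k}_*^2 \le 2h \sum_k \norm{W_k}^2$.
\item[(ii)] If $W_k$ is $k$-odd for every $k$, then $\norm{\sum_k W_k}_*^2 \le \frac12 \sum_k \norm{\beta_k^{-1/2} W_k}^2$.
\item[(iii)] Suppose $u \in L^2(\mu)$ does not depend on $(p_k, a_k)$, is absolutely continuous in $\theta_k$, and has $\partial_k u \in L^2(\mu)$. Then $W = J_k u - v_k \partial_k u$ satisfies $E_k W = 0$ and $\norm{W} \le 3 \norm{\partial_k u}$.
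\end{enumerate}
\end{lemma}

\begin{proof}
The identities $R G_0 R = -G_0$ and $R J_k R = J_k^* + \sigma_k/h$ give $G^* = RGR$. Hence $G^* 1 = 0$, which is invariance. Next,
\[
\ip{F}{G_0 F} = \frac{1}{2h} \sum_k \ip{F}{\sigma_k F},
\qquad
1_k^+ E_k 1_k^- + 1_k^- E_k 1_k^+ = \tfrac12 (E_k - \sigma_k E_k \sigma_k).
\]
Therefore
\[
\cE(F) = \frac{1}{2h} \sum_k \Big( \norm{F - E_k F}^2 + \norm{E_k \sigma_k F}^2 \Big) + \frac12 \sum_k \norm{\beta_k^{1/2} (F - R_k F)}^2.
\]
In (i), $\ip{F}{W_k} = \ip{F - E_k F}{W_k}$. In (ii), $\ip{F}{W_k} = \frac12 \ip{F - R_k F}{W_k}$. Both claims follow from the Cauchy-Schwarz inequality.

In (iii), $H_k u = v_k \partial_k u$. Since $q'(b) = -h^{-1} \sgn(b) q(b)$, integration by parts in $b$ gives
\[
E_k J_k u = -h^{-1} E_k(\sigma_k u) = E_k H_k u.
\]
The event $a_k > 0$ has probability $1/2$, and given this event the step length $a_k - b$ has second moment $6h^2$. So \eqref{eq:flow} gives $\norm{J_k u}^2 \le 3 \norm{\partial_k u}^2$.
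\end{proof}

\subsection{The test function}

Fix a smooth, compactly supported vector field $\xi = (\xi_1, \ldots, \xi_d)$ on $\R^d$. Define
\[
\psi_k = E_k(\xi_k p_k) = \int q(a_k - t) \, (\xi_k p_k)(\Phi_k^t z) \, dt,
\qquad
\psi = \sum_k \psi_k.
\]
Each $\psi_k$ is $k$-odd and depends only on $(\theta, p_k, a_k)$. The main estimate describes its dependence on the other positions. Let $\nabla_{-k}$ be the gradient in $\theta^{(-k)}$.

\begin{lemma}
\label{lem:sensitivity}
The function $\psi_k$ is locally Lipschitz in $\theta^{(-k)}$, and
\[
\nabla_{-k} \psi_k = A_k + B_k + D_k,
\]
where the three terms are $k$-odd, $\R^{d-1}$-valued functions of $(\theta, p_k, a_k)$ satisfying $E_k B_k = 0$ and
\[
\norm{A_k} \le C \norm{\nabla \xi_k},
\qquad
\norm{B_k} \le C h \norm{\xi_k},
\qquad
\norm{\beta_k^{-1/2} D_k} \le C h^{3/2} \norm{\xi_k}.
\]
\end{lemma}

\begin{proof}
Write $\xi$, $g$ and $a$ for $\xi_k$, $g_k$ and $a_k$, and set $w = \nabla_{-k} U$. Regard $\xi$, $g$ and $w$ as functions of the $k$th coordinate, with a prime for its derivative. Then $|g'| \le 1$ and $|w'| \le 1$. In this proof only, $y_t$, $p_t$ and $v_t$ denote the position, momentum and direction of coordinate $k$ at time $t$ along $\Phi_k$. Let $\delta$ denote the total gradient in $\theta^{(-k)}$ with $(y_0, p_0)$ held fixed.

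\emph{Step 1: variation of the reflections.} Let $e$ be an endpoint of $I_k$. For every $s$, $U(e) - U(y_s) = |p_s|$, so convexity gives
\begin{equation}
\label{eq:convex}
|g(e)| \, |e - y_s| \ge |p_s|.
\end{equation}
In particular $g(e) \ne 0$. By the implicit function theorem, $e$ is continuously differentiable in $\theta^{(-k)}$ and
\[
\delta e = \frac{w(y_0) - w(e)}{g(e)}.
\]
Let $e_1, \ldots, e_n$ be the endpoints met in going from time $0$ to time $t$, where $t$ may have either sign. Then $v_t = (-1)^n v_0$, and $y_t$ is obtained by reflecting $y_0 + v_0 t$ successively in $e_1, \ldots, e_n$. Both $y_t$ and $p_t = v_t (|p_0| + U(y_0) - U(y_t))$ are locally Lipschitz in $\theta^{(-k)}$, with constants growing at most linearly in $|t|$. For $p_t$ this uses that the sign changes only where the modulus vanishes. This justifies differentiating $\psi_k$ under the integral.

If $t$ is not a reflection time, then
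\[
\delta y_t = v_t \zeta_t, \qquad \text{where } \zeta_t = \sum_{i=1}^n \zeta^{(i)}, \quad \zeta^{(i)} = 2 (-1)^i v_0 \, \delta e_i.
\]
The first reflection occurs after time $|e_1 - y_0|$, and later ones are separated by the length of $I_k$. Hence $\sum_i |e_i - y_0| \le |t|$. Also $|e_i - y_s| \le |t|$ for $s$ between $0$ and $t$. By \eqref{eq:convex},
\begin{equation}
\label{eq:shift}
|p_s| \sum_{i=1}^n |\zeta^{(i)}| \le 2 t^2 \qquad \text{for all $s$ between $0$ and $t$.}
\end{equation}

\emph{Step 2: two formulas.} Put $u_t = \xi(y_t) p_t$, so that $\dot u_t = |p_t| \xi'(y_t) - g(y_t) \xi(y_t)$. The chain rule gives $\delta u_t = p_t (\nabla_{-k} \xi)(y_t) + \Delta_t$, where
\begin{equation}
\label{eq:form1}
\Delta_t = \xi(y_t) \, v_t \big( w(y_0) - w(y_t) \big) + \zeta_t \dot u_t.
\end{equation}
The function $v_t (w(y_0) - w(y_t))$ has derivative $-w'(y_t)$ between reflections, and it changes by $g(e_i) \zeta^{(i)}$ on passing the $i$th reflection. Therefore also
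\begin{equation}
\label{eq:form2}
\Delta_t = -\xi(y_t) \int_0^t w'(y_s) \, ds + \zeta_t |p_t| \xi'(y_t) + \xi(y_t) \sum_{i=1}^n \zeta^{(i)} \big( g(e_i) - g(y_t) \big).
\end{equation}
Thus $\nabla_{-k} \psi_k = E_k(p_k \nabla_{-k} \xi_k) + S$, where $S = \int q(a - t) \Delta_t \, dt$. The other two terms in this identity are $k$-odd, so $S$ is too.

\emph{Step 3: the leading term.} Define
\[
B_k = -\int q(a - t) \int_0^t \xi(y_s) w'(y_s) \, ds \, dt.
\]
Reversing time shows that $B_k$ is $k$-odd. Minkowski's inequality and invariance give $\norm{B_k} \le Ch \norm{\xi}$. In the variables $\tilde z = \Phi_k^a z$ and $b = a - t$, the inner integral is $\int_{-a}^{-b} (\xi w')(\Phi_k^s \tilde z) \, ds$. This is antisymmetric in $(a, b)$, so $E_k B_k = 0$.

\emph{Step 4: the remainder.} Let $N_t = \big| \int_0^t |\xi'(y_s)| \, ds \big|$. It bounds the oscillation of $\xi(y_s)$ between times $0$ and $t$, and $\norm{N_t} \le |t| \, \norm{\xi'}$.

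The function $\zeta_t$ is piecewise constant and jumps only where $u_t = 0$. Hence $\zeta_t u_t$ is absolutely continuous with derivative $\zeta_t \dot u_t$. By \eqref{eq:shift}, $|\zeta_t u_t| \le 2 t^2 |\xi(y_t)|$. Integrating the last term of \eqref{eq:form1} by parts and using $|q'| = q/h$ gives
\[
|S - B_k| \le \int q(a - t) \Big( 2|t| + \frac{2t^2}{h} \Big) \big( |\xi(y_0)| + N_t \big) dt.
\]
On the other hand, \eqref{eq:form2}, \eqref{eq:shift} and $|g(e_i) - g(y_t)| \le |t|$ give
\[
|S - B_k| \le \int q(a - t) \Big( |t| N_t + 2 t^2 |\xi'(y_t)| + \frac{2 |t|^3}{|p_0|} \big( |\xi(y_0)| + N_t \big) \Big) dt.
\]
Use the first bound when $|p_0| < h^2$ and the second otherwise. For $j \le 4$, $\int q(a - t) |t|^j dt \le C (h + |a|)^j$. It follows that $|S - B_k| \le M + Y$, where
\[
M = C h \Big( 1 + \frac{|a|}{h} \Big)^3 \min\Big\{ 1, \frac{h^2}{|p_0|} \Big\} |\xi(y_0)|
\]
and $Y \ge 0$ collects the terms containing $N_t$ or $\xi'$. Minkowski's inequality, applied first with $a$ fixed, gives $\norm{Y} \le C h^2 \norm{\xi'}$.

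Let $D_k$ be the projection of $S - B_k$ onto the centered ball of radius $M$, and set
\[
A_k = E_k(p_k \nabla_{-k} \xi_k) + (S - B_k - D_k).
\]
Both are $k$-odd because $R_k M = M$. Since $|S - B_k - D_k| \le Y$, the bound on $A_k$ holds. Finally $\theta$, $p_0$ and $a$ are independent, and $\E \min\{1, h^4/p_0^2\} \le 2h^2$. Hence
\[
\norm{\beta_k^{-1/2} D_k}^2
\le \frac{C \norm{\xi}^2}{h} \, \E\Big[ (p_0^2 + h^2) \min\Big\{ 1, \frac{h^4}{p_0^2} \Big\} \Big]
\le C h^3 \norm{\xi}^2. \qedhere
\]
\end{proof}

\begin{lemma}
\label{lem:key}
The function $\psi$ belongs to $\Dom(G)$, it satisfies $\norm{\psi}^2 \le 2 \norm{\xi}^2$, and
\[
G\psi = \operatorname{div} \xi - \nabla U \cdot \xi + Z + W,
\]
where $\E(Z \mid \theta) = 0$, $\norm{Z} \le C \norm{\nabla \xi}$ and $\norm{W}_*^2 \le C \big( h \norm{\nabla \xi}^2 + h^3 \norm{\xi}^2 \big)$.
\end{lemma}

\begin{proof}
The $\psi_k$ are orthogonal by parity and $\E p_k^2 = 2$, which gives the bound on $\psi$. Next, $J_k \psi_k = 0$ and $\partial_{a_k} \psi_k = E_k H_k(\xi_k p_k)$, where
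\[
H_k(\xi_k p_k) = |p_k| \partial_k \xi_k - g_k \xi_k \in L^2(\mu).
\]
Thus $\psi \in \Dom(G)$ and
\begin{equation}
\label{eq:three}
G\psi = \sum_k E_k H_k(\xi_k p_k) + \sum_j J_j(\psi - \psi_j) - 2 \sum_k \beta_k \psi_k.
\end{equation}
Each sum is now divided between the main term, $Z$ and $W$.

\emph{The first sum.} Integration by parts gives
\[
\norm{g_k \xi_k}^2 = \E \big[ 2 g_k \xi_k \partial_k \xi_k + \xi_k^2 \partial_k g_k \big],
\]
and so
\begin{equation}
\label{eq:hardy}
\norm{g_k \xi_k} \le 2 \norm{\partial_k \xi_k} + \norm{\xi_k}.
\end{equation}
Let $g^\flat$ be $g_k$ truncated to $[-1/h, 1/h]$ and let $g^\sharp = g_k - g^\flat$. Then $(g^\sharp)^2 \le g_k g^\sharp$ and $\partial_k g^\sharp \le h^2 g_k^2$ almost everywhere. The same integration by parts, applied to $\E[\xi_k^2 g^\sharp g_k]$, yields
\[
\norm{g^\sharp \xi_k} \le 2 \norm{\partial_k \xi_k} + h \norm{g_k \xi_k}.
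\]
By \eqref{eq:flow}, $\norm{(I - E_k)(g^\flat \xi_k)} \le 2 \norm{\partial_k \xi_k} + 2h \norm{\xi_k}$. Together with \eqref{eq:hardy}, these give
\[
\norm{(I - E_k) H_k(\xi_k p_k)} \le C \big( \norm{\partial_k \xi_k} + h \norm{\xi_k} \big).
\]
By Lemma~\ref{lem:generator}(i), the projections $E_k$ may therefore be removed from the first sum, with the difference placed in $W$. What remains is
\[
\operatorname{div} \xi - \nabla U \cdot \xi + \sum_k (|p_k| - 1) \partial_k \xi_k.
\]
The last sum has conditional mean zero and norm at most $\norm{\nabla \xi}$, and is placed in $Z$.

\emph{The second sum.} By parity, Lemma~\ref{lem:sensitivity} and $\beta \le 1$,
\[
\sum_j \norm{\partial_j (\psi - \psi_j)}^2 = \sum_k \norm{\nabla_{-k} \psi_k}^2 \le C \big( \norm{\nabla \xi}^2 + h^2 \norm{\xi}^2 \big).
\]
So Lemma~\ref{lem:generator}(iii) and (i) allow $J_j$ to be replaced by $v_j \partial_j$, with the difference placed in $W$. What remains is
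\[
\sum_k v^{(-k)} \cdot A_k + \sum_k v^{(-k)} \cdot B_k + \sum_k v^{(-k)} \cdot D_k.
\]
The function $v_j (A_k)_j$ is odd under $R_j$ and $R_k$ and invariant under the other $R_i$. These functions have conditional mean zero given $\theta$, and they are orthogonal for distinct unordered pairs $\{j, k\}$. Hence the first term has squared norm at most $2 \sum_k \norm{A_k}^2$, and it is placed in $Z$.

For the second term, $E_k(v^{(-k)} \cdot B_k) = 0$, and $\norm{v^{(-k)} \cdot B_k} = \norm{B_k}$ because the $v_j$ are independent signs. For the third, $v^{(-k)} \cdot D_k$ is $k$-odd and $\norm{\beta_k^{-1/2} v^{(-k)} \cdot D_k} = \norm{\beta_k^{-1/2} D_k}$. By Lemma~\ref{lem:generator}(i) and (ii) respectively, both terms have $\norm{\cdot}_*^2 \le C h^3 \norm{\xi}^2$. They are placed in $W$.

\emph{The third sum.} By \eqref{eq:beta}, \eqref{eq:flow} and \eqref{eq:hardy},
\[
\norm{\beta_k^{1/2} \psi_k}
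\le \norm{\beta_k^{1/2} p_k \xi_k} + h^{1/2} \norm{(I - E_k)(\xi_k p_k)}
\le C h^{3/2} \big( \norm{\xi_k} + \norm{\partial_k \xi_k} \big).
\]
Since $\beta_k \psi_k$ is $k$-odd, Lemma~\ref{lem:generator}(ii) places this sum in $W$.
\end{proof}

\subsection{The spectral gap}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Identify $L^2(\Pi)$ with the functions of $\theta$ in $L^2(\mu)$. Then
\[
P_{h,T} f = \E\big( (I - TG)^{-1} f \mid \theta \big).
\]
This operator is self-adjoint because $G^* = RGR$ and $R$ fixes functions of $\theta$. Let $f \in L^2(\Pi)$ have mean zero, and define $F$ and $\cD$ as in \eqref{eq:resolvent}. Then $\ip{f}{P_{h,T} f} = \norm{F}^2 + T \cE(F) \ge 0$. So $P_{h,T}$ is positive semidefinite, and its gap is the infimum of $\cD/\norm{f}^2$. Also
\begin{equation}
\label{eq:small}
\norm{f - F} \le \cD^{1/2}, \qquad \cE(F) \le \cD/T.
\end{equation}

\emph{Lower bound on the gap.} Let $\cL = \Delta - \nabla U \cdot \nabla$, and let $\varphi$ be smooth and compactly supported. Bochner's identity
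\[
\norm{\cL \varphi}^2 = \norm{\nabla^2 \varphi}^2 + \E \big[ \nabla \varphi^T \nabla^2 U \, \nabla \varphi \big]
\]
and convexity give $\norm{\nabla^2 \varphi} \le \norm{\cL \varphi}$. Since $\norm{\nabla \varphi}^2 = -\ip{\varphi - \E \varphi}{\cL \varphi}$, the Poincar\'e inequality gives $\norm{\nabla \varphi}^2 \le C_P \norm{\cL \varphi}^2$.

Apply Lemma~\ref{lem:key} with $\xi = \nabla \varphi$. Since $\ip{f}{Z} = 0$, \eqref{eq:resolvent} yields
\[
\ip{f}{\cL \varphi} = \ip{f - F}{\cL \varphi + Z} + T^{-1} \ip{F - f}{\psi} - \ip{F}{W}.
\]
By \eqref{eq:small} and the bounds in Lemma~\ref{lem:key},
\[
\ip{f}{\cL \varphi}^2 \le C \cD \norm{\cL \varphi}^2 \Big( 1 + \frac{C_P}{T^2} + \frac{h}{T} + \frac{h^3 C_P}{T} \Big).
\]
The functions $\cL \varphi$ are dense in the mean-zero subspace of $L^2(\Pi)$ \cite{cfm}. Let $\cL \varphi \to f$ and use $h \le T$ to obtain the claimed lower bound.

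\emph{Upper bound on the gap.} Let $f$ be a smooth, compactly supported function minus its mean. By Lemma~\ref{lem:generator}(iii) and (i),
\[
Gf = v \cdot \nabla f + W, \qquad \norm{W}_*^2 \le 18 h \norm{\nabla f}^2.
\]
The function $v \cdot \nabla f$ is orthogonal to $f$ and has norm $\norm{\nabla f}$. Since $\E \beta_k^{-1} \le 3/h^3$, Lemma~\ref{lem:generator}(ii) also gives $\norm{v \cdot \nabla f}_*^2 \le 2 h^{-3} \norm{\nabla f}^2$. Now $\cD = -T \ip{F}{Gf}$, so \eqref{eq:small} implies
\[
\cD \le C \big( \min\{ T^2, T/h^3 \} + hT \big) \norm{\nabla f}^2 \le C \min\{ T^2, T/h^3 \} \norm{\nabla f}^2,
\]
using $h \le \min\{1, T\}$. The infimum of $\norm{\nabla f}^2/\norm{f}^2$ is $1/C_P$, and the gap is at most one. This gives the claimed upper bound.
\end{proof}

\subsection{Exact simulation}

\begin{proof}[Proof of Proposition~\ref{prop:exact}]
The variables $(\theta, p)$ are stored exactly. Each lag $a_k$ is stored symbolically, as a known number plus an integer combination of endpoints of earlier intervals $I_k$ from the same iteration. By doubling and bisection, the endpoints of an interval of length $\ell$ can be enclosed to accuracy $\eta \le 1$ with $C \log((2 + \ell)/\eta)$ evaluations of $U$. These enclosures are kept, and they are refined only when a comparison requires it. Step 2(b) needs no evaluations.

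\emph{Thinning.} Fix $k$, write $a = a_k$, and let $\ell$ be the length of $I_k$. Step 2(a) applies $\Phi_k^t$ with intensity
\[
j(t) \, dt = h^{-2} e^{-(t - a)/h} \, 1\{ t > a > 0 \} \, dt.
\]
At each event of a Poisson process with rate $6/h$, determine whether $a > 0$. If so, find a number $\tilde a \in [\max\{0, a - h\}, a]$ and an interval $\tilde I \supseteq I_k$ whose endpoints are within $\eta$ of those of $I_k$, where
\[
2\eta \le \ell, \qquad 2\eta (1 + a/\ell) \le h.
\]
Let $s$ be $\tilde a$ plus an exponential variable with mean $2h$, and run the reflected motion in $\tilde I$ for time $s$. Discard the result if it lies outside $I_k$.

Otherwise the final position and direction are those of $\Phi_k^t$, where $t$ is the time spent in $I_k$. The map $s \mapsto t$ is a piecewise translation which covers $(a, \infty)$ exactly once, up to a null set. For $t > a$,
\[
0 \le s - t \le 2\eta (1 + t/\ell) \le h + (t - a).
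\]
So $t$ is proposed with intensity $3 h^{-2} e^{-(s - \tilde a)/(2h)} \ge (3/e) j(t)$. Keep it with probability equal to the ratio of $j(t)$ to this intensity. This simulates step 2(a) exactly. The new position is known, the new $p_k$ takes one evaluation, and the new lag $a - t$ again has the required symbolic form.

\emph{Cost.} The comparisons at an event are the sign of $a$, the sign of $t - a$, and the acceptance test. The last compares $t - a$ with a known number whose conditional density is at most $1/h$. Let $\omega$ be the smallest margin in the comparisons that are made, and put
\[
\Lambda = 2 + \ell + \ell^{-1} + |a| + s + h^{-1} + \omega^{-1},
\]
with $s = 0$ if none is drawn.

Suppose the state has law $\mu$. Since $\theta_k$ is conditionally uniform on $I_k$, $\E \ell^2 \le 12 C_P \le 12\kappa$. Since $\partial_k g_k \le 1$, $\ell^2 \ge 8 |p_k|$. Each margin has a density, possibly defective, bounded by $C/h$. Hence $\E \Lambda^{1/2} \le C\kappa$.

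Let $N$ be the number of events for coordinate $k$ in one iteration, and let $\Lambda_*$ be two plus the sum of their values of $\Lambda$. The absolute values of the integer coefficients in a stored lag add up to at most $C \Lambda_*^2$. Enclosures of accuracy $\Lambda_*^{-C}$ therefore settle all the comparisons, and the coordinate uses at most $C N \log \Lambda_*$ evaluations.

The law of $N$ does not depend on the initial state, and $\E N^2 \le C (T/h)^2$. The bound $\nu \le M\Pi$ is preserved by the chain. By stationarity of $\mu$ and the compensation formula for the Poisson events,
\[
\E_\nu \Lambda_*^{1/2} \le C M \kappa \, T/h.
\]
Jensen's inequality gives $\E_\nu \log^2 \Lambda_* \le C \log^2(2M\kappa)$. The Cauchy-Schwarz inequality and $T/h = \kappa^{2/3}$ now bound the expected cost of coordinate $k$ by $C \kappa^{2/3} \log(2M\kappa)$. Sum over $k$.
\end{proof}

\end{document}
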